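\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Dh}{\widehat D}
\newcommand{\sa}{\mathsf a}
\newcommand{\sn}{\mathsf n}

\begin{document}

\title[Infinitely many components of Anosov representations]{Complex cataclysms and the components of the space of Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
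We prove that, for every $n\geq 3$, the Borel Anosov representations of a closed surface group in $\PSL_n(\C)$ form infinitely many connected components, even modulo the mapping class group. The components are distinguished by a winding class in $H^1(S;\Z)$, and we show that every cohomology class occurs. The examples are complex cataclysms along a short curve, for which we reduce both the Anosov property and the winding class to questions about exponential sums in one real variable. The same phenomenon occurs in real Lie groups, including inside a higher Teichm\"uller component for $\PU(2,2)$. As an application, the Anosov representations of one surface group in $\PSL_3(\C)$ uniformize closed complex threefolds of infinitely many homotopy types.
\end{abstract}
\maketitle

Throughout, $\Gamma$ is the fundamental group of a closed oriented surface $S$ of genus $g\geq2$. The \emph{Anosov representations} of F.~Labourie \cite{La}, extended by O.~Guichard and A.~Wienhard \cite{GW2}, form an open set of discrete and faithful representations of $\Gamma$ in a semisimple Lie group. For the group $\PSL_2(\C)$ they are the quasi-Fuchsian representations, and the shape of this open set is classical.

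\begin{thm}[Bers \cite{Be}]
The quasi-Fuchsian representations of $\Gamma$ in $\PSL_2(\C)$ are parametrized, up to conjugation, by the product of two Teichm\"uller spaces. In particular they form a connected set.
\end{thm}

In higher rank there is no substitute for the quasiconformal methods behind this theorem, and the first question is to understand the connected components. The standard examples are obtained by composing a Fuchsian representation with a linear representation of $\SL_2$ and deforming. The irreducible representation gives the \emph{$n$--Fuchsian} representations. These deform to the Hitchin representations in $\PSL_n(\R)$ \cite{Hi,La} and to the quasi-Hitchin representations in $\PSL_n(\C)$ \cite{DS,AMTW}. A reducible one gives the representations of T.~Barbot \cite{Ba}, who raised the question of connectedness for $\SL_3(\R)$; see \cite{BD,BF} for recent work on this family. Further non-Hitchin examples were found by Z.~Yao and J.~Zhang \cite{YZ}.

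Guichard and Wienhard \cite{GW1} attached to an Anosov representation characteristic classes in the cohomology of the unit tangent bundle $T^1S$, and used them to separate components. In the examples that they treat these are torsion classes, and so take finitely many values. For certain $3$--manifold groups the convex cocompact representations in $\PSL_2(\C)$ have infinitely many components \cite{CM}. We know of no earlier example of this behavior for a closed surface group.

A natural way to explore the Anosov locus is by \emph{cataclysms}. These shearing deformations are due to W.~Thurston \cite{Th,Bo}, and were constructed for Anosov representations by G.~Dreyer \cite{Dr}; see also \cite{Pf,Ju}, and \cite{MMMZ} for complex parameters. Along a simple closed curve they are the bendings of \cite{JM}. Small cataclysms remain Anosov by openness, and what happens for large parameters is left open in \cite{Dr}. We will see that a complex cataclysm can leave the Anosov locus and enter it again in a different component.

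\subsection*{Results}
We say that $\rho\colon\Gamma\to\PSL_n(\C)$ is \emph{$r$--Anosov} if it is Anosov for the stabilizer of an $r$--plane, and \emph{Borel Anosov} if this holds for every $r=1,\dots,n-1$. An $r$--Anosov representation has a limit curve $\xi^r\colon\partial\Gamma\to\mathbb P(\Lambda^r\C^n)$. Lift it to a continuous curve $v$ of nonzero vectors. For $\gamma\in\Gamma$, the ratio of $\rho(\gamma)v(z)$ to $v(\gamma z)$ is a map from the circle $\partial\Gamma$ to $\C^*$. Its degree, as a function of $\gamma$, is the \emph{winding class}
$$
w_r(\rho)\in\Hom(\Gamma,\Z)=H^1(S;\Z).
$$
This class is invariant under deformation, and satisfies $w_{n-r}=-w_r$. It vanishes on real representations and on those that factor through $\SL_2(\C)$. Our main result is that it obeys no inequality of Milnor--Wood type, and indeed no constraint at all.

\begin{thm}\label{thm:main} \textsc{(Winding Theorem)}
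Let $n\geq3$ and $1\leq r\leq n-1$, with $r\neq n/2$. Every class in $H^1(S;\Z)$ is equal to $w_r(\rho)$ for some Borel Anosov representation $\rho\colon\Gamma\to\PSL_n(\C)$.
\end{thm}

\begin{cor}\label{cor:main} \textsc{(Components)}
For $n\geq3$, the space of Borel Anosov representations of $\Gamma$ in $\PSL_n(\C)$ has infinitely many connected components, and they fall into infinitely many orbits under $\Out(\Gamma)$. The same is true of the representations that are $r$--Anosov for all $r\in\Theta$, for every nonempty $\Theta\subset\{1,\dots,n-1\}$ other than $\{n/2\}$.
\end{cor}

The examples come from a general criterion. Let $x\in\C^n$ have strictly decreasing real parts, and let $\beta\in(\C^*)^n$. In \S\ref{sect:construction} we associate to $(x,\beta)$ and to a nonseparating simple closed curve $c$ a \emph{pinching family} of representations $\rho_\ep$. The holonomy of $c$ has eigenvalues $e^{\ep x_j}$, and $\beta$ is the parameter of a complex cataclysm along $c$. On the complement of $c$, the family converges as $\ep\to0$ to the $n$--Fuchsian representation of a surface with cusps. In \S\ref{sect:sums} we write down explicit functions $\Dh_r$, $E_r$, $E_r^*$ of a real variable $t$, built from the exponentials $e^{tx_j}$.

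\begin{thm}\label{thm:short} \textsc{(Cataclysms along a short curve)}
Suppose that none of the functions $\Dh_r$, $E_r$, $1\leq r\leq n-1$, has a real zero. Then $\rho_\ep$ is Borel Anosov for all small $\ep>0$, and
$$
w_r(\rho_\ep)=-\mu_r\,c^*,
$$
where $c^*\in H^1(S;\Z)$ is dual to $c$, and where $2\pi\mu_r$ is the change in the argument of $E_rE_r^*/\Dh_r^{\,2}$ along the real line.
\end{thm}

Nonzero winding already appears among the complex cataclysms of $n$--Fuchsian representations; see Proposition~\ref{pro:fuchsian}. It is also not confined to complex groups.

\begin{thm}\label{thm:real} \textsc{(Real Lie groups)}
Each of the following spaces has infinitely many connected components modulo $\Out(\Gamma)$.
\begin{enumerate}
\item The space of maximal representations of $\Gamma$ in $\PU(2,2)$ that are Anosov for a minimal parabolic subgroup.
\item The space of $2$--Anosov representations of $\Gamma$ in $\SL_n(\R)$, for $n\geq6$.
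\end{enumerate}
\end{thm}

The first statement contrasts with a theorem of C.~Davalo \cite{Da}: for the subgroup $\mathrm{Sp}_4(\R)$, a maximal Borel Anosov representation is Hitchin.

Finally, a Borel Anosov representation in $\PSL_3(\C)$ acts freely, properly and cocompactly on an open subset $\Omega_\rho$ of the flag variety of $\C^3$ \cite{GW2,KLP2}. The winding class can be detected in the topology of the quotient.

\begin{thm}\label{thm:flag} \textsc{(Flag threefolds)}
Let $\rho\colon\Gamma\to\PSL_3(\C)$ be Borel Anosov, and write $w_1(\rho)=mu$ with $m\geq0$ and $u$ primitive. Then
$$
H_2(\Omega_\rho/\Gamma;\Z)\cong\Z^3\oplus(\Z/m\Z)^2 .
$$
Consequently, for fixed $S$, the closed complex threefolds $\Omega_\rho/\Gamma$ realize infinitely many homotopy types.
\end{thm}

\subsection*{Remarks}
The winding class is the non-torsion part of a characteristic class of the kind introduced in \cite{GW1}. Up to sign, it is the integral over the fibres of $T^1S\to S$ of the first Chern class of the attracting line bundle. What is new here is that it can be nonzero, and arbitrary.

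Pinching families are a higher rank version of the plumbing construction for Kleinian groups \cite{Kr,Mc}. The proof that they are Anosov follows an idea of T.~Weisman \cite{We}, that the stability of a representation with cusps should be checked on the peripheral subgroups. We cannot quote his results directly, because our families diverge on the curves that cross $c$. The product estimate that we use is an elementary case of the avalanche principle \cite{DK}. The duality argument behind Theorem~\ref{thm:flag} follows D.~Dumas and A.~Sanders \cite{DS}.

We do not settle Barbot's question, and we say nothing about the number of components of Borel Anosov representations in $\PSL_n(\R)$, where all the $w_r$ vanish. We also do not know whether the winding classes, together with the torsion invariants, determine the component.

\section{Anosov representations}

We recall the facts that we need, and then define the winding class. We identify $\PSL_n(\C)$ with $\mathrm{PGL}_n(\C)$, and represent its elements by invertible matrices of any determinant.

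\subsection{Singular values and limit curves}
For an invertible matrix $M$ with singular values $\sigma_1\geq\dots\geq\sigma_n$, set $\gap_r(M)=\sigma_r/\sigma_{r+1}$. This is also the ratio of the two largest singular values of $\Lambda^rM$. When $\gap_r(M)>1$, let $U_r(M)\in\mathbb P(\Lambda^r\C^n)$ be the longest axis of the image of the unit ball under $\Lambda^rM$. Let $|\gamma|$ be the word length for some finite generating set of $\Gamma$. The boundary $\partial\Gamma$ is an oriented circle, and $\Gamma$ preserves its orientation.

\begin{thm}[\cite{KLP1,BPS,GGKW,GW2}]\label{thm:anosov}
A representation $\rho\colon\Gamma\to\PSL_n(\C)$ is $r$--Anosov if and only if there are $C,\alpha>0$ such that $\gap_r(\rho(\gamma))\geq Ce^{\alpha|\gamma|}$ for all $\gamma\in\Gamma$. This condition is open, and is unchanged if $r$ is replaced by $n-r$. When it holds, there is a continuous equivariant map $\xi^r$ from $\partial\Gamma$ to the Grassmannian of $r$--planes, viewed in $\mathbb P(\Lambda^r\C^n)$, such that:
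\begin{enumerate}
\item $U_r(\rho(\gamma_m))\to\xi^r(z)$ whenever $\gamma_m\to z\in\partial\Gamma$;
\item $\xi^r(z)$ and $\xi^{n-r}(z')$ are transverse whenever $z\neq z'$;
\item $\xi^r$ depends continuously on $\rho$ in the uniform topology.
\end{enumerate}
\end{thm}

\subsection{The winding class}
Let $\rho$ be $r$--Anosov. Complex line bundles on a circle are trivial, so $\xi^r$ has a continuous lift $v\colon\partial\Gamma\to\Lambda^r\C^n-\{0\}$. Define $\lambda_\gamma\colon\partial\Gamma\to\C^*$ by
$$
\Lambda^r\rho(\gamma)\,v(z)=\lambda_\gamma(z)\,v(\gamma z),
$$
and set $w_r(\rho)(\gamma)=\deg\lambda_\gamma$.

\begin{lem}\label{lem:winding}
The map $w_r(\rho)\colon\Gamma\to\Z$ is a homomorphism, and is independent of all choices. In addition:
\begin{enumerate}
\item $w_r$ is locally constant and invariant under conjugation;
\item $w_r(\rho\circ\phi)=\pm w_r(\rho)\circ\phi$ for every automorphism $\phi$ of $\Gamma$;
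\item $w_{n-r}(\rho)=-w_r(\rho)$;
\item $w_r$ changes sign when $\rho$ is replaced by its complex conjugate or by its dual. So it vanishes if $\rho$ is real or self-dual.
\end{enumerate}
\end{lem}

\begin{proof}
Rescaling the matrix of $\rho(\gamma)$ multiplies $\lambda_\gamma$ by a constant. Replacing $v$ by $fv$ multiplies it by $f/(f\circ\gamma)$, which has degree $0$. Up to a constant, $\lambda_{\gamma\gamma'}=(\lambda_\gamma\circ\gamma')\lambda_{\gamma'}$, so that $w_r(\rho)$ is a homomorphism. Uniformly close limit curves have uniformly close lifts, which gives (1). The limit curve of $\rho\circ\phi$ is the composition of $\xi^r$ with the homeomorphism of $\partial\Gamma$ induced by $\phi$, which gives (2).

For (3), let $v'$ lift $\xi^{n-r}$, with multipliers $\lambda'_\gamma$. The function $K(z,z')=v(z)\wedge v'(z')$ does not vanish on the annulus of pairs of distinct points, and
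$$
\lambda_\gamma(z)\lambda'_\gamma(z')K(\gamma z,\gamma z')=\det\rho(\gamma)\,K(z,z').
$$
Take degrees along a core curve of the annulus. This curve is homotopic to its image under $\gamma$, so $\deg\lambda_\gamma+\deg\lambda_\gamma'=0$.

Complex conjugation reverses degrees. The $r$th exterior power of the dual of $\rho$ is projectively isomorphic to $\Lambda^{n-r}\rho$. Together with (3), this gives (4).
\end{proof}

\section{Preliminaries}

\subsection{Exponential sums}\label{sect:sums}
Let $N$ be the $n\times n$ matrix with entries $1$ just above the diagonal and $0$ elsewhere. Fix $r$, and write $d=r(n-r)$. The space $\Lambda^r\C^n$ has a basis $e_I$ indexed by the $r$--element subsets $I\subset\{1,\dots,n\}$. Let $\|I\|$ be the sum of the elements of $I$, and set
$$
I^+=\{1,\dots,r\},\qquad I^-=\{n-r+1,\dots,n\}.
$$
Then $\|J\|-\|I\|\leq d$, with equality only for $(I,J)=(I^+,I^-)$. The \emph{corner minor} $\Delta_r(M)$ of a matrix $M$ is the $(I^+,I^-)$ entry of $\Lambda^rM$.

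Let $x\in\C^n$ satisfy $\operatorname{Re}x_1>\dots>\operatorname{Re}x_n$, and let $\beta\in(\C^*)^n$. Set
$$
Y=N+\diag(x).
$$
Let $B$ be the polynomial in $Y$ that acts by $(-1)^j\beta_j$ on the $x_j$--eigenline of $Y$. Write $x_I=\sum_{i\in I}x_i$ and $\beta_I=\prod_{i\in I}\beta_i$. Let $p_I$ be the product of the numbers $(x_i-x_j)^{-1}$ over the pairs $i<j$ with exactly one element in $I$. Note that $p_I>0$ when $x$ is real. Define
$$
D_r(t)=\Delta_r(e^{tY}),\qquad
E_r(t)=\sum_Ip_I\beta_I\,e^{tx_I},\qquad
E^*_r(t)=\sum_Ip_I\beta_I^{-1}e^{tx_I}.
$$

The derivation of $\Lambda^r\C^n$ induced by $Y$ lowers $\|I\|$ by at most $1$. Therefore the $(I,J)$ entry of $\Lambda^re^{tY}$ is zero if $\|J\|<\|I\|$, and otherwise vanishes to order at least $\|J\|-\|I\|$ at $t=0$. In particular
$$
\Dh_r(t)=t^{-d}D_r(t)
$$
is an entire function of $(t,x)$, with $\Dh_r(0)=\Delta_r(e^N)$.

\begin{lem}\label{lem:formula}
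With signs that depend only on $n$ and $r$,
$$
D_r(t)=\pm\sum_I(-1)^{\|I\|}p_Ie^{tx_I},\quad
\Delta_r(Be^{tY})=\pm E_r(t),\quad
\Delta_r(B^{-1}e^{tY})=\pm E_r^*(t).
$$
\end{lem}

\begin{proof}
Identify $\C^n$ with $\C[\zeta]/\prod_j(\zeta-x_j)$ by setting $e_n=1$ and $e_{k-1}=(\zeta-x_k)e_k$. Then $Y$ is multiplication by $\zeta$, and $e_{n-b}$ is a monic polynomial of degree $b$. The first coordinate is $e_1^*(P)=\sum_jP(x_j)/\pi_j$, where $\pi_j=\prod_{i\neq j}(x_j-x_i)$. The other coordinates satisfy $e^*_{a+1}=e_a^*\circ(Y-x_a)$. For a function $\varphi$, triangular changes of bases and the Cauchy--Binet formula now give
$$
\Delta_r(\varphi(Y))=\pm\det\Big(\sum_j\frac{\varphi(x_j)x_j^{a+b}}{\pi_j}\Big)_{0\leq a,b<r}
=\pm\sum_I\frac{\prod_{i\in I}\varphi(x_i)}{\prod_{i\in I,\,j\notin I}(x_i-x_j)}.
$$
The last denominator is $(-1)^{\|I\|-\|I^+\|}p_I^{-1}$.
\end{proof}

We call $(x,\beta)$ \emph{transverse} if none of the functions $\Dh_r$, $E_r$ has a real zero. Passing to complementary subsets shows that
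\begin{equation}\label{eq:dual}
E_r^*(t)=(\beta_1\cdots\beta_n)^{-1}e^{t(x_1+\dots+x_n)}E_{n-r}(-t),
\end{equation}
so that the $E_r^*$ then have no real zero either.

Set $\mathbf m(t)=\max_I|e^{tx_I}|$. As $t\to\pm\infty$, each of our sums is dominated, with an exponential margin, by its term $I=I^\pm$. For transverse $(x,\beta)$ there is consequently a constant $C$ such that, for all real $t$,
\begin{equation}\label{eq:lower}
|E_r(t)|,\ |E_r^*(t)|\geq \mathbf m(t)/C,\qquad |D_r(t)|\geq \mathbf m(t)\min(1,|t|)^d/C.
\end{equation}
For the same reason, the logarithmic derivatives of $E_r$, $E_r^*$ and $\Dh_r$ are bounded on $\R$.

For a continuous function $F\colon\R\to\C^*$, let $\Var F$ be the change of a continuous argument of $F$ from $-\infty$ to $+\infty$, when this exists. The function $E_rE_r^*/D_r^2$ tends to $1$ at both ends, and $t^{2d}>0$ for $t\neq0$. Hence
$$
\mu_r=\mu_r(x,\beta)=\frac1{2\pi}\Var\big(E_rE_r^*/\Dh_r^{\,2}\big)
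$$
is an integer, defined as soon as these three functions have no real zero.

\begin{lem}\label{lem:generic}
If $x$ is real, or close enough to a given real vector with decreasing coordinates, then no $\Dh_r$ has a real zero. For such an $x$, suppose that $E_r$ and $E_r^*$ have no real zero for one value of $r$. Then there is $\beta'$ arbitrarily close to $\beta$ such that $(x,\beta')$ is transverse and $\mu_r(x,\beta')=\mu_r(x,\beta)$.
\end{lem}

\begin{proof}
Let $x$ be real. Adding a multiple of the identity to $Y$ does not change the sign of $D_r$, so we may assume that $Y$ has nonnegative entries. Then so does the induced derivation of $\Lambda^r\C^n$, and the corner entry of its $d$th power is positive. Thus $\Dh_r(t)>0$ for $t\geq0$. Conjugation by $\diag((-1)^j)$ shows that $\Dh_r(-t)$ is the function $\Dh_r(t)$ of the vector $-x$. Since we have not used the order of the $x_j$, it is positive as well. For nearby $x$, nonvanishing persists on a compact interval by continuity, and outside it because one term dominates.

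For each $r'$ and each real $t$, the equation $E_{r'}(t)=0$ defines a complex hypersurface in the torus of parameters $\beta$. The pairs $(t,\beta)$ that solve it form a real analytic set of dimension at most $2n-1$, whose projection to the torus has measure zero. So the transverse parameters are dense. Finally, replacing $\beta$ by $\beta'$ changes $E_r$ and $E_r^*$ by $\mathrm O(|\beta'-\beta|\,\mathbf m(t))$. By the first inequality in \eqref{eq:lower}, they are multiplied by functions uniformly close to $1$, and the integer $\mu_r$ is unchanged.
\end{proof}

\subsection{Sharp matrices}
Let $\Pi$ be the orthogonal projection of $\Lambda^r\C^n$ onto the line $\C e_{I^+}$. We say that an invertible matrix $M$ is \emph{$\eta$--sharp} if, for every $r$, some scalar multiple of $\Lambda^rM$ lies within $\eta$ of $\Pi$ in operator norm. Let $\mathcal C(\theta)$ be the cone of vectors $v$ with $\|v-\Pi v\|\leq\theta\|\Pi v\|$.

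\begin{lem}\label{lem:product}
Let $\eta\leq1/100$, and let $M_1,\dots,M_l$ be $\eta$--sharp, with $l\geq 1$. Then $\gap_r(M_i)\geq32$, and the product $M=M_1\cdots M_l$ satisfies
$$
\Lambda^rM\big(\mathcal C(1)\big)\subset\mathcal C(2\eta),\qquad
\gap_r(M)\geq\prod_i\gap_r(M_i)^{1/5}.
$$
\end{lem}

\begin{proof}
Let $A_i$ be the multiple of $\Lambda^rM_i$ that is close to $\Pi$. Then $\frac12\leq\sigma_1(A_i)\leq2$ and $\sigma_2(A_i)\leq\eta$, so $\gap_r(M_i)\geq32$. For $v\in\mathcal C(1)$ we have $\|A_iv-\Pi v\|\leq\sqrt2\,\eta\|\Pi v\|$. Hence $A_iv\in\mathcal C(2\eta)$ and $\|\Pi A_iv\|\geq\frac12\|\Pi v\|$.

This proves the inclusion, and shows that $A=A_1\cdots A_l$ has $\sigma_1(A)\geq2^{-l}$. The product $\sigma_1\sigma_2$ is submultiplicative, so $\sigma_1\sigma_2(A)\leq4^l/\prod_i\gap_r(M_i)$. Therefore $\gap_r(M)\geq\prod_i(\gap_r(M_i)/16)$. To conclude, note that $y/16\geq y^{1/5}$ for $y\geq32$.
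\end{proof}

\section{Cataclysms along a short curve}

We now construct the representations $\rho_\ep$ and prove that they are Anosov.

\subsection{Pinching families}\label{sect:construction}
In $\PSL_2(\R)$, set
$$
\sn_u=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad
\sa_\tau=\begin{pmatrix}e^{\tau/2}&0\\0&e^{-\tau/2}\end{pmatrix},\qquad
\omega=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
Let $\iota\colon\mathrm{PGL}_2(\C)\to\PSL_n(\C)$ be the irreducible representation, in a basis such that
$$
\iota(\sn_u)=e^{uN},\qquad \iota(\sa_\tau)=e^{\tau\diag(x^0)},\qquad\text{where } x^0_j=\tfrac{n+1}2-j .
$$
The matrix $\iota(\omega)$ is then antidiagonal.

Let $c\subset S$ be a nonseparating simple closed curve, and let $\Gamma_0$ be the fundamental group of $S-c$. We have presentations
$$
\Gamma_0=\Big\langle a_i,b_i,c_+,c_-\ \Big|\ \prod_{i=1}^{g-1}[a_i,b_i]\,c_+c_-=1\Big\rangle,\qquad
\Gamma=\langle\Gamma_0,s\mid sc_-s^{-1}=c_+^{-1}\rangle .
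$$
The class $c^*\in H^1(S;\Z)$ is defined by $c^*(s)=1$ and $c^*(\Gamma_0)=0$.

Fix a complete hyperbolic metric of finite area on $S-c$, with holonomy $\rho_0\colon\Gamma_0\to\PSL_2(\R)$. Both loops $c_\pm$ carry the boundary orientation. With the appropriate convention for this orientation, $\rho_0(c_\pm)=f_\pm\sn_1f_\pm^{-1}$ for some $f_\pm\in\PSL_2(\R)$. Set
$$
F_\pm=\iota(f_\pm),\qquad A_\ep=\diag(\ep^{-1},\dots,\ep^{-n}),\qquad Z=\diag\big((-1)^j\big).
$$
Projectively $A_\ep=\iota(\sa_{\log\ep})$. Also $A_\ep NA_\ep^{-1}=\ep N$ and $ZNZ=-N$.

A \emph{pinching family} for $(x,\beta)$ is a family of homomorphisms $\rho_\ep\colon\Gamma\to\PSL_n(\C)$, defined for small $\ep>0$, whose restrictions to $\Gamma_0$ converge to $\iota\circ\rho_0$ as $\ep\to0$, and such that
\begin{equation}\label{eq:family}
\begin{aligned}
F_+^{-1}\rho_\ep(c_+)F_+&=e^{N+\ep\diag(x)}=A_\ep^{-1}e^{\ep Y}A_\ep,\\
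F_-^{-1}\rho_\ep(c_-)F_-&=e^{N-\ep\diag(x)}=A_\ep^{-1}Ze^{-\ep Y}ZA_\ep,\\
F_+^{-1}\rho_\ep(s)F_-&=A_\ep^{-1}BZA_\ep .
\end{aligned}
\end{equation}
Since $B$ commutes with $Y$, these formulas are compatible with the relation $sc_-s^{-1}=c_+^{-1}$. A change of $\beta$ multiplies $\rho_\ep(s)$ by an element of the centralizer of $\rho_\ep(c_+)$. This is the complex cataclysm along $c$.

\begin{lem}\label{lem:existence}
Pinching families exist for every $(x,\beta)$. More generally, let $G$ be $\PSL_n(\C)$ or a connected real form of it that contains $\iota(\PSL_2(\R))$. If the matrices \eqref{eq:family} lie in $G$, there is a pinching family with values in $G$. If two parameters $(x,\beta)$ are joined by a path of parameters with this property, then any two corresponding families with values in $G$ lie, for small $\ep$, in the same component of $\Hom(\Gamma,G)$.
\end{lem}

\begin{proof}
The elements $\rho_0(a_1)$ and $\rho_0(b_1)$ generate a nonelementary group, so their images under $\iota$ act irreducibly on $\C^n$. At a pair with discrete centralizer, the commutator map $G\times G\to G$ is a submersion. It follows that the map $\Hom(\Gamma_0,G)\to G\times G$, given by evaluation on $c_+$ and $c_-$, is a submersion at $\iota\circ\rho_0$.

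Near that point it is therefore the projection of a product of two balls onto one factor. The prescribed values of $\rho_\ep(c_\pm)$ converge to $\iota\rho_0(c_\pm)$, uniformly on compact sets of parameters. All the assertions follow.
\end{proof}

For the rest of this section and the next, we fix a transverse pair $(x,\beta)$ and a pinching family $\rho_\ep$. Constants may depend on them, but not on $\ep$ unless we say so.

\subsection{Passing through the collar}
The following estimate is where transversality is used.

\begin{lem}\label{lem:collar}
For $k\in\Z$ and $0<\ep\leq1$, let $R$ be one of the matrices below, represented by means of \eqref{eq:family}. In the first line we assume $k\neq0$. Then
$$
\Lambda^rR=\Delta_r(R)\big(e_{I^+}\otimes e_{I^-}^*+\mathrm O(\theta)\big),
$$
uniformly in $k$ and $\ep$, with the following values.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
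R&\Delta_r(R)&\theta\\\hline
F_\pm^{-1}\rho_\ep(c_\pm^k)F_\pm& k^d\,\Dh_r(\pm\ep k)&\max(1/|k|,\ep)\\
F_+^{-1}\rho_\ep(c_+^ks)F_-&\pm\ep^{-d}E_r(\ep k)&\ep\\
F_-^{-1}\rho_\ep(s^{-1}c_+^k)F_+&\pm\ep^{-d}E_r^*(\ep k)&\ep
\end{array}
$$
The signs in the last two lines are independent of $k$.
\end{lem}

\begin{proof}
Put $t=\ep k$. In each case $R=A_\ep^{-1}MA_\ep$, where $M$ is one of the upper triangular matrices $e^{tY}$, $Ze^{-tY}Z$, $Be^{tY}Z$, $ZB^{-1}e^{tY}$. The $(I,J)$ entry of $\Lambda^rR$ is $\ep^{-d'}$ times that of $\Lambda^rM$, where $d'=\|J\|-\|I\|$. The values of $\Delta_r(R)$ follow from Lemma~\ref{lem:formula}.

Consider another entry, so that $d'\leq d-1$. In the last two lines the entries of $\Lambda^rM$ are $\mathrm O(\mathbf m(t))$. By \eqref{eq:lower}, the ratio of our entry to the corner entry is $\mathrm O(\ep)$.

For $M=e^{tY}$, the entry of $\Lambda^rM$ vanishes if $d'<0$, and is otherwise $\mathrm O\big(\mathbf m(t)\min(1,|t|)^{d'}\big)$. By \eqref{eq:lower}, the ratio is at most a constant times
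$$
\big(\ep/\min(1,|t|)\big)^{d-d'}=\max(1/|k|,\ep)^{d-d'}.
$$
The case $M=Ze^{-tY}Z$ is the same.
\end{proof}

\subsection{The Anosov property}
We identify $\PSL_2(\R)$ with the unit tangent bundle of the upper half-plane $\HH$, so that the identity is the upward vector at $i$. The geodesic flow is right multiplication by $\sa_\tau$, and the forward endpoint of $f$ is $f\infty$.

Let $\Gamma_0$ act on $\HH$ by $\rho_0$, and form $\Gamma\times_{\Gamma_0}\HH$. This is a disjoint union of hyperbolic planes, one for each vertex of the Bass--Serre tree of the splitting of $\Gamma$. Join the parabolic point $f_+\infty$ of the plane $\HH$ to the parabolic point $s\cdot f_-\infty$ of the plane $s\HH$, and extend equivariantly. Each parabolic point is then joined to exactly one other, and the joins are the edges of the tree.

Fix a base point $o\in\HH$. Choose $y_0$ so large that the translates of the two closed horoballs $f_\pm\{\operatorname{Im}\geq y_0\}$ are pairwise disjoint and miss the orbit of $o$. For $\gamma\in\Gamma$, the \emph{path of $\gamma$} runs from $o$ to $\gamma o$. It visits the planes along the geodesic of the tree, passes from one to the next through the parabolic points that join them, and is a hyperbolic geodesic in each plane.

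\begin{pro}\label{pro:decomposition}
Let $0<\eta\leq1/100$. For every small enough $\ep$ there is $\alpha=\alpha(\ep)>0$ such that all but finitely many $\gamma\in\Gamma$ admit a factorization
$$
\rho_\ep(\gamma)=\iota(f)\,M_1\cdots M_l\,\iota(f')^{-1}
$$
with the following properties. Both $f$ and $f'$ are unit vectors at $o$, and $f$ is the initial vector of the path of $\gamma$. Each $M_i$ is $\eta$--sharp. For every $r$,
$$
\sum_i\log\gap_r(M_i)\geq\alpha|\gamma| .
$$
\end{pro}

\begin{proof}
We choose a length $L$, then a height $H$, and then $\ep$. Take $L$ such that $e^{-L}\leq\eta/2$, so that $\iota(\sa_\tau)$ is $\eta/2$--sharp for $\tau\geq L$.

The path of $\gamma$ meets the horoballs in two kinds of arcs. An arc of the first kind enters and leaves one horoball. An arc of the second kind is the union of two vertical rays in horoballs whose centers are joined. Call an arc \emph{deep} if it is of the second kind, or if it is of the first kind and reaches height $H$ in the coordinate given by $f_\pm$.

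The rest of the path consists of geodesic segments, which stay in a region on which $\Gamma$ acts cocompactly. Cut each such segment of length at least $L$ into pieces of length between $L$ and $2L$. Call the other segments \emph{short}.

Write the tangent vectors to the path at its endpoints and cutting points, in order, as $\gamma_if_i$. Here $\gamma_i\in\Gamma$, and $f_i$ lies in a compact subset of $\PSL_2(\R)$ that depends only on $H$. We take $\gamma_i=1$ at the first point and $\gamma_i=\gamma$ at the last. At the ends of deep arcs we make a specific choice below. To the $i$th piece attach the matrix
$$
\iota(f_{i-1})^{-1}\rho_\ep(\gamma_{i-1}^{-1}\gamma_i)\,\iota(f_i).
$$
The product of these matrices is $\iota(f)^{-1}\rho_\ep(\gamma)\iota(f')$.

\emph{Deep arcs.} The vector with which a deep arc begins is a translate of $f_\pm\sn_u\sa_{\log y_0}\kappa$, and the vector with which it ends is a translate of $f_\pm\sn_{u'}\sa_{\log y_0}\omega\kappa'$. Here $\kappa$ and $\kappa'$ are rotations through angles $\mathrm O(1/H)$. Absorbing powers of $c_\pm$ into $\gamma_{i-1}$ and $\gamma_i$, we arrange that $u,u'\in[0,1)$, and we take these two vectors as $f_{i-1}$ and $f_i$.

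For an arc of the first kind, $\gamma_{i-1}^{-1}\gamma_i=c_\pm^k$, with $|k|\geq H$ if $H$ is large. For an arc of the second kind, $\gamma_{i-1}^{-1}\gamma_i$ is of the form $c_+^ks$ or $s^{-1}c_+^k$. The matrix of the arc is thus
$$
\iota(\sn_u\sa_{\log y_0}\kappa)^{-1}\,R\,\iota(\sn_{u'}\sa_{\log y_0}\omega\kappa'),
$$
with $R$ as in Lemma~\ref{lem:collar}. Upper triangular matrices preserve the lines spanned by $e_{I^+}$ and by $e^*_{I^-}$, and $\iota(\omega)$ takes $e^*_{I^-}$ to a multiple of $e^*_{I^+}$. By Lemma~\ref{lem:collar}, this matrix is $\mathrm O(1/H+\ep)$--sharp. We fix $H$ so that it is $\eta/2$--sharp for all small $\ep$.

\emph{Other pieces.} For a segment of length $\tau\leq2L$, the element $\gamma_{i-1}^{-1}\gamma_i$ lies in $\Gamma_0$, and its image under $\rho_0$ is $f_{i-1}\sa_\tau f_i^{-1}$. It therefore belongs to a fixed finite set. As $\ep\to0$, the matrix of the segment is uniformly close to $\iota(\sa_\tau)$. If $\tau\geq L$, it is $\eta$--sharp for small $\ep$.

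Except for finitely many $\gamma$, each short segment is adjacent to a deep arc, and we merge it with such an arc. Multiplication by $\iota(\sa_\tau)$ with $\tau\geq0$, on either side, preserves $\eta/2$--sharpness. So the matrix of a deep arc, merged with one or two short segments, is $\eta$--sharp for small $\ep$. This gives the factorization.

\emph{Growth.} Now fix $\ep$. Let $g_i\in\Gamma$ be the element that corresponds to the factor $M_i$, so that $\gamma=g_1\cdots g_l$. Each $g_i$ either lies in a fixed finite set, or is of the form $g'c_\pm^kg''$ with $g'$ and $g''$ in a fixed finite set. The eigenvalues of $\rho_\ep(c_\pm)$ have distinct moduli, so in the second case $\log\gap_r(M_i)$ is bounded below by an increasing affine function of $|k|$. In all cases $\log\gap_r(M_i)\geq\log32$. Hence $\log\gap_r(M_i)\geq\alpha|g_i|$ for some $\alpha=\alpha(\ep)>0$, and we sum over $i$.
\end{proof}

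Proposition~\ref{pro:decomposition}, Lemma~\ref{lem:product} and Theorem~\ref{thm:anosov} give the first half of Theorem~\ref{thm:short}.

\begin{cor}\label{cor:anosov}
For all small $\ep>0$, the representation $\rho_\ep$ is Borel Anosov. \qed
\end{cor}

\section{The limit curve and its winding}

We fix $r$, and write $\xi_\ep$ for the limit curve $\xi^r$ of $\rho_\ep$.

\subsection{The limit curve seen from the complement of $c$}
The limit set of $\Gamma_0$ in $\partial\Gamma$ is a Cantor set. Its complementary arcs correspond to the parabolic points of $\rho_0(\Gamma_0)$. There is a continuous, monotone, $\Gamma_0$--equivariant map $h\colon\partial\Gamma\to\R\mathbb P^1$ of degree one, which collapses the closure of each complementary arc to the corresponding parabolic point, and makes no other identification.

Let $\nu\colon\R\mathbb P^1\to\mathbb P(\Lambda^r\C^n)$ be the Veronese curve, defined by $\nu(f\infty)=[\Lambda^r\iota(f)e_{I^+}]$. For $u\in\R$, the line $\nu(u)$ is spanned by
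$$
V(u)=\Lambda^re^{uN}e_{I^-},
$$
a vector whose $I^-$--coordinate is $1$.

\begin{pro}\label{pro:convergence}
As $\ep\to0$, the curves $\xi_\ep$ converge uniformly to $\nu\circ h$.
\end{pro}

\begin{proof}
Fix $\eta$, and take $\ep$ as in Proposition~\ref{pro:decomposition}. Let $z$ belong to a complementary arc, and let $\gamma_m\to z$. For large $m$, the path of $\gamma_m$ leaves the plane $\HH$ through the parabolic point $h(z)$. So its initial vector $f$ is independent of $m$, and $f\infty=h(z)$.

Write $\rho_\ep(\gamma_m)=\iota(f)M^{(m)}\iota(f'_m)^{-1}$, where $M^{(m)}$ is a product of $\eta$--sharp matrices. After passing to a subsequence and rescaling, $\Lambda^rM^{(m)}$ converges to a map of rank one. This map does not vanish on all of $\mathcal C(1)$, so its image lies in $\mathcal C(2\eta)$ by Lemma~\ref{lem:product}. By Theorem~\ref{thm:anosov}(1), the line $\xi_\ep(z)$ lies in $\Lambda^r\iota(f)\,\mathcal C(2\eta)$.

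Since $f$ ranges over a compact set, $\xi_\ep(z)$ is within $\mathrm O(\eta)$ of $\nu(h(z))$. The complementary arcs are dense and both maps are continuous, so this holds for all $z$.
\end{proof}

\subsection{Computation of the winding class}
Let $\ell$ be the linear form on $\Lambda^r\C^n$ given by the $I^+$--coordinate of $\Lambda^re^{iN}v$. Then
$$
\ell(e_{I^+})=1,\qquad \ell(V(u))=\Dh_r(0)\,(u+i)^d .
$$
So $\ell$ does not vanish on any of the lines $\nu(u)$, $u\in\R\mathbb P^1$. The same is true of $\ell_f=\ell\circ\Lambda^r\iota(f)^{-1}$ for every $f\in\PSL_2(\R)$. Since $\PSL_2(\R)$ is connected, the ratio $\ell_f/\ell_{f'}$ of two such forms has degree $0$ along $\nu$.

\begin{pro}\label{pro:winding}
For all small $\ep>0$, we have $w_r(\rho_\ep)=-\mu_r(x,\beta)\,c^*$.
\end{pro}

\begin{proof}
By Proposition~\ref{pro:convergence}, for small $\ep$ we can lift $\xi_\ep$ by the normalization $\ell_{f_+}(v)=1$. For a generator $\gamma$ of $\Gamma_0$, the multiplier $\lambda_\gamma$ converges uniformly to a ratio $\ell_f/\ell_{f'}$, evaluated along $\nu\circ h$. So $w_r(\rho_\ep)$ vanishes on $\Gamma_0$, and it remains to evaluate it on $s$.

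For $z\in\partial\Gamma$, let $v^-$ span the line $\Lambda^rF_-^{-1}\xi_\ep(s^{-1}z)$, and set $v^+=\Lambda^r(A_\ep^{-1}BZA_\ep)v^-$. By \eqref{eq:family}, $v^+$ spans $\Lambda^rF_+^{-1}\xi_\ep(z)$. The ratio
$$
\Phi(z)=\ell(v^+)/\ell(v^-)
$$
is a continuous function $\partial\Gamma\to\C^*$. Up to a constant it differs from $\lambda_s(s^{-1}z)$ by the factor $\ell_{f_+}/\ell_{f_-}$, evaluated on $\xi_\ep(s^{-1}z)$, and this factor has degree $0$. Thus $w_r(\rho_\ep)(s)=\deg\Phi$.

Set $h_+(z)=f_+^{-1}h(z)$ and $h_-(z)=f_-^{-1}h(s^{-1}z)$. The sets $\mathcal A_\pm=h_\pm^{-1}(\R)$ are the two open arcs into which the fixed points of $c_+$ divide $\partial\Gamma$. As $z$ runs along $\mathcal A_\pm$ in the positive direction, $h_\pm(z)$ increases from $-\infty$ to $+\infty$. Below, $\mathrm o(1)$ denotes a quantity that tends to $0$ with $\ep$, uniformly in $z$.

Let $z\in\mathcal A_+$, and put $u=h_+(z)$ and $k=\lfloor u\rfloor$. By Proposition~\ref{pro:convergence}, the line $\Lambda^rF_+^{-1}\xi_\ep(c_+^{-k}z)$ is spanned by a vector $v'=V(u-k)+\mathrm o(1)$. We may take
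$$
v^+=\Lambda^r\big(F_+^{-1}\rho_\ep(c_+^k)F_+\big)v',\qquad
v^-=\Lambda^r\big(F_-^{-1}\rho_\ep(s^{-1}c_+^k)F_+\big)v'.
$$
The logarithmic derivative of $E_r^*$ is bounded, so Lemma~\ref{lem:collar} gives
$$
\ell(v^-)=\pm\ep^{-d}E_r^*(\ep u)\,(1+\mathrm o(1)).
$$
We claim that
$$
\ell(v^+)=\Dh_r(\ep u)\,(u+i)^d\,(1+\mathrm o(1)).
$$
Indeed, for $|k|\geq k_0$ Lemma~\ref{lem:collar} gives this with a relative error $\mathrm O(1/k_0)+\mathrm o(1)$. For $|k|<k_0$ we have $v^+=V(u)+\mathrm o(1)$, and the claim follows from the formula for $\ell(V(u))$. Since $k_0$ is arbitrary, the claim is proved. Hence
$$
\Phi(z)=\pm\ep^d\,\frac{\Dh_r(\ep u)}{E_r^*(\ep u)}\,(u+i)^d\,(1+\mathrm o(1))\qquad\text{on }\mathcal A_+ .
$$

For $z\in\mathcal A_-$, put $u=h_-(z)$ and $k=\lfloor u\rfloor$. We argue in the same way, starting from the line $\Lambda^rF_-^{-1}\xi_\ep(c_-^{-k}s^{-1}z)$ and using the elements $c_-^k$ and $sc_-^k=c_+^{-k}s$. This gives
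$$
\Phi(z)=\pm\ep^{-d}\,\frac{E_r(-\ep u)}{\Dh_r(-\ep u)}\,(u+i)^{-d}\,(1+\mathrm o(1))\qquad\text{on }\mathcal A_- .
$$

The arguments of $\Dh_r/E_r^*$ and $E_r/\Dh_r$ have limits at $\pm\infty$, and the argument of $(u+i)^d$ changes by $-d\pi$ along $\R$. Adding the contributions of the two arcs,
$$
2\pi\deg\Phi=\big(\Var(\Dh_r/E_r^*)-d\pi\big)+\big(-\Var(E_r/\Dh_r)+d\pi\big)+\mathrm o(1)=-2\pi\mu_r+\mathrm o(1).
$$
Both $\deg\Phi$ and $\mu_r$ are integers, so $\deg\Phi=-\mu_r$ for small $\ep$.
\end{proof}

Together with Corollary~\ref{cor:anosov}, this proves Theorem~\ref{thm:short}.

\section{Components and geometric consequences}

\subsection{Realizing every class}
We make $\mu_r$ large in the following way. One intermediate eigenvalue of $c$ is given a small imaginary part, and the corresponding $\beta_j$ is made very large. The terms of $E_r$ that involve this eigenvalue then dominate over a long interval, on which they turn many times around the origin. In $E_r^*$ the same terms are negligible.

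\begin{lem}\label{lem:turns}
Let $q_0\colon\R\to(0,\infty)$ be continuous, and suppose that $q_0(t)e^{\alpha_\pm|t|}$ has a finite positive limit as $t\to\pm\infty$, for some $\alpha_\pm>0$. Let $m\geq1$ be an integer. For all small $\delta>0$ there is $b=b(\delta)\in\C^*$, with $|b|\to\infty$ as $\delta\to0$, that has the following property. If $q\colon\R\to\C$ is continuous and $|q/q_0-1|\leq\frac12$, then $1+be^{i\delta t}q(t)$ has no real zero and
$$
\Var\big(1+be^{i\delta t}q(t)\big)=2\pi m .
$$
\end{lem}

\begin{proof}
For small $\delta$, the intermediate value theorem gives $t_-<0<t_+$ such that $t_+-t_-=2\pi m/\delta$ and $q_0(t_-)=q_0(t_+)$. Call this common value $1/R$, and set $b=Re^{-i\delta t_-}$. As $\delta\to0$, at least one of $|t_\pm|$ is large, so $R\to\infty$.

We have $|\arg q|\leq\pi/6$. So $be^{i\delta t}q(t)$ can be a negative real number only when $\delta(t-t_-)$ is within $\pi/6$ of an odd multiple of $\pi$. Such a $t$ is at distance at least $5\pi/(6\delta)$ from both $t_-$ and $t_+$. If $\delta$ is small, the exponential behavior of $q_0$ then gives $Rq_0(t)>4$ when $t_-<t<t_+$, and $Rq_0(t)<\frac14$ otherwise. Hence our function has no zero.

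This applies to every convex combination of $q$ and $q_0$, so we may assume that $q=q_0$. The curve then tends to $1$ at both ends. It meets the negative real axis exactly at the times $t_-+(2k-1)\pi/\delta$, for $k=1,\dots,m$, and crosses it counterclockwise each time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:winding}(3) we may assume that $r<n/2$. The zero class is realized by the $n$--Fuchsian representations. Any other class is $m$ times a primitive class, with $m\geq1$. The mapping class group acts transitively on primitive classes, so we can write it as $-mc^*$ for some nonseparating curve $c$. By Theorem~\ref{thm:short}, it suffices to find a transverse pair $(x,\beta)$ with $\mu_r=m$.

Let $j=r+1$. Since $r<n/2$, this index belongs to neither $I^+$ nor $I^-$. Take
$$
x_j=x_j^0+i\delta,\quad\beta_j=b,\qquad x_k=x_k^0,\quad \beta_k=1\quad\text{for }k\neq j .
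$$
Set
$$
P(t)=\sum_{I\not\ni j}p_Ie^{tx_I^0},\qquad Q(t)=\sum_{I\ni j}p_Ie^{tx_I^0},\qquad q=Q/P .
$$
Then
$$
E_r=P\,(1+be^{i\delta t}q),\qquad E_r^*=P\,(1+b^{-1}e^{i\delta t}q).
$$

Let $P_0$, $Q_0$, $q_0$ be the same functions for $\delta=0$. The coefficients $p_I$ tend to positive numbers as $\delta\to0$, so $P/P_0$ and $q/q_0$ tend to $1$ uniformly on $\R$. The terms $I^\pm$ both occur in $P_0$, so $q_0$ satisfies the hypothesis of Lemma~\ref{lem:turns}. We choose $b=b(\delta)$ by that lemma.

As $\delta\to0$, the functions $E_r$ and $E_r^*$ have no real zero, and
$$
\Var E_r=2\pi m+\mathrm o(1),\qquad \Var E_r^*=\mathrm o(1).
$$
The ratio of $\Dh_r$ to its value for $\delta=0$ also tends to $1$ uniformly. This holds on compact intervals by continuity, and near $\pm\infty$ because the dominant exponents $x_{I^\pm}$ do not depend on $\delta$. So $\Var\Dh_r=\mathrm o(1)$, and $\mu_r=m$ for small $\delta$. By Lemma~\ref{lem:generic}, a small change of $\beta$ makes the pair transverse without changing $\mu_r$.
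\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Choose $r\in\Theta$ with $r\neq n/2$. By Lemma~\ref{lem:winding}, the subgroup $w_r(\rho)(\Gamma)\subset\Z$ depends only on the $\Out(\Gamma)$--orbit of the component of $\rho$. By Theorem~\ref{thm:main}, every subgroup of $\Z$ occurs for some Borel Anosov representation.
\end{proof}

\subsection{Cataclysms of Fuchsian representations}
Take $n=2$, $x=x^0$ and $\beta=(1,1)$. This pair is transverse, and the matrices \eqref{eq:family} lie in $\PSL_2(\R)$. By Lemma~\ref{lem:existence} and Corollary~\ref{cor:anosov}, there is a pinching family of Fuchsian representations. Its composition with $\iota$ is a pinching family of $n$--Fuchsian representations for the parameters $x=x^0$ and $\beta=(1,\dots,1)$.

It follows from Lemma~\ref{lem:existence} that every pinching family lies, for small $\ep$, in the component of $\Hom(\Gamma,\PSL_n(\C))$ that contains the $n$--Fuchsian representations. So the infinitely many components found above all lie in a single component of the representation variety.

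\begin{pro}\label{pro:fuchsian}
Let $n\geq3$. For every nonseparating simple closed curve $c$, there is an $n$--Fuchsian representation that has a Borel Anosov complex cataclysm $\rho$ along $c$ with $w_1(\rho)=c^*$.
\end{pro}

\begin{proof}
We keep $x=x^0$ and change only $\beta$ in the above family. Take $\beta_1=i$, $\beta_2=-Re^{i\pi/4}$ with $R$ large, and $\beta_k=1$ for $k\geq3$. For $r=1$,
$$
E_1=P+\beta_2p_2e^{tx_2},\qquad E_1^*=\overline P+\beta_2^{-1}p_2e^{tx_2},\qquad\text{where }
P=ip_1e^{tx_1}+\sum_{k\geq3}p_ke^{tx_k}.
$$
The argument of $P$ increases from $0$ to $\pi/2$, and equals $\pi/4$ at a single point $t_0$.

The imaginary part of $e^{-i\pi/4}E_1$ therefore vanishes only at $t_0$, where it changes from negative to positive. For large $R$, the real part is negative at $t_0$. So $E_1$ has no real zero, and $\Var E_1=\pi/2-2\pi$. For large $R$ the ratio $E_1^*/\overline P$ is uniformly close to $1$, and tends to $1$ at both ends, so $\Var E_1^*=-\pi/2$. Since $\Dh_1$ is positive, $\mu_1=-1$. We conclude by Lemma~\ref{lem:generic} and Theorem~\ref{thm:short}.
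\end{proof}

\subsection{Real Lie groups}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
(1) Let $n=4$. The group $\iota(\PSL_2(\R))$ preserves the skew-Hermitian form defined by $\langle e_j,e_{5-j}\rangle=(-1)^j$, all other products of basis vectors being zero. The projective unitary group of this form is $\PU(2,2)$. Suppose that
\begin{equation}\label{eq:unitary}
x_{5-j}=-\overline{x_j},\qquad\beta_{5-j}=1/\overline{\beta_j}\qquad\text{for all }j.
\end{equation}
Then $N$ and $\diag(x)$ lie in the Lie algebra of the unitary group, while $B$ and $Z$ both multiply the form by $-1$. So the matrices \eqref{eq:family} lie in $\PU(2,2)$.

The set of parameters satisfying \eqref{eq:unitary} is connected, and contains $(x^0,(1,1,1,1))$. By Lemma~\ref{lem:existence} we obtain pinching families in $\PU(2,2)$, in the same component as $4$--Fuchsian representations. The latter are maximal in $\mathrm{PSp}_4(\R)$, hence in $\PU(2,2)$, and the Toledo invariant is locally constant \cite{BIW}. So these families are maximal. A representation in $\PU(2,2)$ is Anosov for a minimal parabolic subgroup exactly when it is Borel Anosov in $\PSL_4(\C)$. It remains to find transverse parameters \eqref{eq:unitary} with $\mu_1$ arbitrarily large.

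Take
$$
x=\big(\tfrac32,\ \tfrac12+i\delta,\ -\tfrac12+i\delta,\ -\tfrac32\big),\qquad\beta=(1,\ b,\ 1/\bar b,\ 1).
$$
Then $E_1=P(1+be^{i\delta t}q)$, where
$$
P=p_1e^{3t/2}+p_4e^{-3t/2}+\bar b^{-1}p_3e^{(-1/2+i\delta)t},\qquad q=p_2e^{t/2}/P .
$$
Let $P_0$ be the sum of the first two terms of $P$ for $\delta=0$, and let $q_0$ be the corresponding quotient. Given $m\geq1$, choose $b=b(\delta)$ by Lemma~\ref{lem:turns}. As $\delta\to0$, both $P/P_0$ and $q/q_0$ tend to $1$ uniformly. So $E_1$ has no real zero, and $\Var E_1=2\pi m+\mathrm o(1)$.

By \eqref{eq:unitary} we have $E_1^*(t)=\overline{E_1(-t)}$, so the same is true of $E_1^*$. By \eqref{eq:dual}, $E_3$ has no real zero. Writing $b=Re^{i\theta}$,
$$
e^{-i(\theta+\delta t)}E_2(t)=R\big(p_{12}e^{2t}+p_{24}e^{-t}\big)+R^{-1}\big(p_{13}e^{t}+p_{34}e^{-2t}\big)+\mathrm O(1),
$$
uniformly in $t$. For small $\delta$ the coefficients $p_I$ are close to positive numbers and $R$ is large, so the right-hand side has positive real part. With Lemma~\ref{lem:generic}, this shows that $(x,\beta)$ is transverse. As before $\Var\Dh_1=\mathrm o(1)$, so $\mu_1=2m$. We conclude as in the proof of Corollary~\ref{cor:main}.

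(2) Let $\rho\colon\Gamma\to\PSL_3(\C)$ be one of the representations constructed for Theorem~\ref{thm:main}, with $w_1(\rho)(\Gamma)=m\Z$. It can be deformed to a $3$--Fuchsian representation, so it lifts to $\SL_3(\C)$. Let $\rho_\R$ be the resulting representation on $\C^3\oplus\R^{n-6}=\R^n$, with trivial action on the second summand.

The singular values of $\rho_\R(\gamma)$ are those of $\rho(\gamma)$, each repeated twice, together with $n-6$ copies of $1$. Since $\sigma_1\sigma_2\sigma_3=1$, we have $\sigma_1^3\geq\gap_1(\rho(\gamma))^2$. Therefore $\gap_2(\rho_\R(\gamma))\geq\gap_1(\rho(\gamma))^{2/3}$, and $\rho_\R$ is $2$--Anosov. Its limit planes are the complex lines $\xi^1(z)$.

These planes form a bundle over $\partial\Gamma$ with a $\Gamma$--invariant orientation, and this property persists throughout the component of $\rho_\R$. Choosing a continuous oriented frame of the bundle, we obtain multipliers $\lambda_\gamma\colon\partial\Gamma\to\mathrm{GL}_2^+(\R)$. Their classes in $\pi_1(\mathrm{GL}_2^+(\R))=\Z$ define a homomorphism $\Gamma\to\Z$, well defined up to sign. As in Lemma~\ref{lem:winding}, its image depends only on the $\Out(\Gamma)$--orbit of the component. At $\rho_\R$ this image is $m\Z$, and $m$ is arbitrary.
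\end{proof}

\subsection{Flag threefolds}
Let $X$ be the variety of flags of $\C^3$, with its two projections to the planes $\mathbb P_1=\mathbb P(\C^3)$ and $\mathbb P_2=\mathbb P(\Lambda^2\C^3)$. For a Borel Anosov representation $\rho$, the image $\mathcal L_k\subset\mathbb P_k$ of $\xi^k$ is a Jordan curve. Let $K_k\subset X$ be its preimage, and set $K=K_1\cup K_2$. The domain of discontinuity of \cite{GW2,KLP2} is $\Omega_\rho=X-K$.

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
We use \v Cech cohomology with integer coefficients. Lefschetz duality gives $\Gamma$--equivariant isomorphisms $H_q(\Omega_\rho)\cong H^{6-q}(X,K)$. Since $K$ has dimension $3$ and $X$ has no odd cohomology, $\Omega_\rho$ is connected and $H_1(\Omega_\rho)=0$. The spectral sequence of the covering $\Omega_\rho\to\Omega_\rho/\Gamma$, together with $H_2(\Gamma)=\Z$ and $H_3(\Gamma)=0$, gives
$$
H_2(\Omega_\rho/\Gamma)\cong\Z\oplus H^4(X,K)_\Gamma ,
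$$
where the subscript denotes coinvariants.

Let $y_k\in H^2(X)$ be the pullback of the hyperplane class of $\mathbb P_k$. Then $y_1y_2=y_1^2+y_2^2$, and $y_1^2$, $y_2^2$ form a basis of $H^4(X)$. The group $H^2(\mathbb P_1,\mathcal L_1)$ has a basis $\tilde y_1$, $\theta_1$. Here $\theta_1$ comes from the generator of $H^1(\mathcal L_1)$, and $-\tilde y_1$ is the relative Chern class of the tautological line bundle, trivialized along $\mathcal L_1$ by a lift of $\xi^1$. An element $\gamma\in\Gamma$ fixes $\theta_1$, and changes this trivialization by the multiplier $\lambda_\gamma$. So it sends $\tilde y_1$ to $\tilde y_1\pm w_1(\rho)(\gamma)\theta_1$.

By the Leray--Hirsch theorem,
$$
H^4(X,K_1)=\Z y_1^2\oplus\Z\,\tilde y_1y_2\oplus\Z\,\theta_1y_2 .
$$
This is an extension of $H^4(X)$ by $\Z\theta_1y_2$. The element $\gamma$ fixes the lifts of $y_1^2$, and moves each lift of $y_2^2$ by $\pm w_1(\rho)(\gamma)\theta_1y_2$. The same description holds for $H^4(X,K_2)$ with the indices exchanged, and $w_2(\rho)=-w_1(\rho)$.

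By transversality, $K_1\cap K_2$ is the circle of flags $(\xi^1(z),\xi^2(z))$. So $H^3(X,K_1\cap K_2)=0$ and $H^4(X,K_1\cap K_2)=H^4(X)$. By the Mayer--Vietoris sequence, $H^4(X,K)$ is the fibre product of $H^4(X,K_1)$ and $H^4(X,K_2)$ over $H^4(X)$. It is therefore free of rank $4$, with a basis made of $\theta_1y_2$, $\theta_2y_1$ and lifts of $y_1^2$ and $y_2^2$. The images of the maps $\gamma-1$ generate the subgroup $m\Z\,\theta_1y_2\oplus m\Z\,\theta_2y_1$. Hence $H^4(X,K)_\Gamma\cong\Z^2\oplus(\Z/m\Z)^2$, which proves the formula. By Theorem~\ref{thm:main}, every $m\geq0$ occurs.
\end{proof}

\end{document}
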